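\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\Pr{{\mathbb P}}
\def\vep{{\varepsilon}}
\def\p{{\partial}}
\def\la{{\lambda}}
\def\Om{{\Omega}}
\def\M{{\mathcal M}}
\def\DD{{\mathcal D}}
\def\St{{\mathcal S}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}

\begin{document}

\title[Arrest of blow-up for the critical gKdV equation]
{Arrest of blow-up for the critical generalized Korteweg-de Vries equation
by a small multiplicative noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
{\bf Abstract}
We consider the $L^2$-critical generalized Korteweg-de Vries equation with a random
potential of amplitude $\vep$, white in time, smooth and homogeneous in space. The initial
state is any smooth function which leads, without noise, to the stable blow-up of Martel,
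Merle and Rapha\"el. We prove that the noise arrests this blow-up: the existence time tends
to infinity in probability as $\vep$ tends to zero, although it is finite for $\vep=0$.
The soliton concentrates to a width of order $\vep^{2/3}$ and then spreads again. Its
inverse width, as a function of its position, converges to a solution of the linear
Schr\"odinger equation with a white noise potential. We deduce the limit law of the maximal
$H^1$ norm and of the jump of the energy.

\section{Introduction}

The purpose of this article is to decide whether the stable blow-up of the critical
generalized Korteweg-de Vries (gKdV) equation survives a small random perturbation.
Whether a noise can prevent a dispersive collapse has mostly been studied for the nonlinear
Schr\"odinger equation. There, a spatially smooth noise provokes blow-up in the supercritical
case \cite{dBD05}, and the stable log-log blow-up of the critical case persists with positive
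probability \cite{FSZ}, while simulations indicate that a spatially white noise stops the
collapse \cite{DDM}. Prevention of blow-up has been proved for a large noise \cite{BRZ}, and
for a noise which replaces the dispersion \cite{DT}. For stochastic gKdV equations the Cauchy
problem has been studied, see e.g. \cite{MR}, but to our knowledge the effect of a small
noise on the blow-up was not known. The closest work we are aware of is that of Lan
\cite{Lan1}, \cite{Lan2}, on a small deterministic saturation of the nonlinearity. In that
case global existence follows from the conservation laws, whereas the equation studied here
conserves neither mass nor energy.

This equation is, in It\^o form,
\begin{equation}\label{eq}
du+\p_x(\p_x^2u+u^5)\,dt=\vep u\,dW,\qquad u(0)=u_0,\qquad x\in\R .
\end{equation}
Here $W(t,x)=\sum_j\beta_j(t)\phi_j(x)$, the $\beta_j$ are independent Brownian motions, and
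the $\phi_j$ are smooth real functions with
$$
\sum_j\phi_j(x)\phi_j(x')=q(x-x'),\qquad q\in C^\infty(\R),\quad q(0)=1 .
$$
In particular $\sum_j(\p_x^k\phi_j)^2$ is a finite constant for each $k$. This covers the
homogeneous noise of \cite{dBD09} with a kernel in $H^\infty=\bigcap_kH^k(\R)$, and also a
single Brownian motion ($q\equiv1$).

For $\vep=0$, the $L^2$ norm $\|u\|$ and the energy
$$
H(u)=\frac12\int u_x^2-\frac16\int u^6
$$
are conserved, and the solitons are obtained by scaling and translation from
$Q(x)=3^{1/4}\cosh^{-1/2}(2x)$, which solves $Q''-Q+Q^5=0$. By the inequality of
Weinstein \cite{We},
\begin{equation}\label{GN}
H(u)\ge\frac12\|u_x\|^2\Big(1-\frac{\|u\|^4}{\|Q\|^4}\Big),
\end{equation}
solutions with $\|u_0\|<\|Q\|$ are global. Blow-up above this threshold was proved in
\cite{Me}, \cite{MM02}, and was described by Martel, Merle and Rapha\"el
\cite[Theorems 1.1 and 1.2]{MMR1} in the class
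$$
{\mathcal A}=\Big\{Q+h:\ \|h\|_{H^1}<\alpha_0,\ \int_{x>0}x^{10}h^2<1\Big\},
$$
where $\alpha_0$ is a small universal constant. A solution starting in $\mathcal A$ either
leaves a fixed small $L^2$ neighborhood of the family of solitons, or is global and
converges locally to a soliton, or blows up at a finite time $T$ without leaving that
neighborhood. We denote by $\mathcal B$ the set of data of the third kind. It is open in
$\mathcal A$ and contains all the elements of $\mathcal A$ with negative energy, for
instance $(1+a)Q$ for small $a>0$. For $u_0\in\mathcal B$ there is $\ell>0$ such that
\begin{equation}\label{rate}
\|u_x(t)\|\sim\frac{\|Q'\|}{\ell\,(T-t)}\qquad\hbox{as }t\uparrow T .
\end{equation}

We fix $u_0\in{\mathcal B}\cap H^\infty$, and denote by $u^\vep$ the solution of \eqref{eq}
and by $T^\vep$ its maximal existence time, so that $T^0=T<\infty$. Our main result,
Theorem \ref{main}, states that
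$$
T^\vep\longrightarrow+\infty\quad\hbox{in probability as }\vep\downarrow0 .
$$
It also shows that $\|u^\vep_x\|$ culminates at a value of order $\vep^{-2/3}$, and that
the energy increases across the time $T$ by a random amount of order one. Both are
expressed through the solution of
\begin{equation}\label{limit}
d\Psi=\Pi\,d\rho,\qquad d\Pi=\Psi\,d\beta,\qquad\Psi(0)=0,\quad\Pi(0)=1,
\end{equation}
where $\beta$ is a Brownian motion. Up to scaling, $\Psi$ is the inverse width of the
soliton and $\rho$ is its position. The deterministic collapse corresponds to
$\Psi(\rho)=\rho$, whereas the solution of \eqref{limit} returns to zero almost surely.

The idea of the proof comes from the work of de Bouard and Debussche \cite{dBD09} on the KdV
soliton under the same noise (see \cite{WH}, \cite{HZ} for later developments). They split
the solution into a modulated soliton and a remainder, and control the latter up to an exit
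time by applying the It\^o formula to a Lyapunov functional. They find that, in the weighted
spaces of \cite{PW}, the remainder does not accumulate the noise, while the parameters do:
the velocity is a Brownian motion of size $\vep$ and the position integrates it, which gives
an effect of size $\vep t^{3/2}$. At the critical power the generalized kernel of the
linearized operator has one more element, and the parameter which integrates a Brownian
motion is now the width. The noise therefore takes over when the soliton has covered a
distance $\vep^{-2/3}$. This happens however small $\vep$ is, because the collapsing soliton
travels to infinity before the time $T$.

In Section 2 we derive the modulation equations and estimate the remainder. We use the
profile of \cite{MMR1} and a variant of the energy--virial functional introduced there.
In Section 3 we estimate the exit time, identify the limit of the parameters, and continue
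the solution after the rebound. Section 4 contains remarks on the limit equation and on the
scope of the result.

Throughout, $(\cdot,\cdot)$ is the inner product of $L^2(\R)$ and $b_\pm=\max(\pm b,0)$.
We write $d\M(a)$ for the differential of any continuous local martingale whose quadratic
variation is at most $Ca^2dt$.

\section{Modulation and estimate on the remainder}

Let $L=-\p_y^2+1-5Q^4$ and $\Lambda=\frac12+y\p_y$, so that $LQ'=0$, $L\Lambda Q=-2Q$ and
$(\Lambda Q,Q)=0$. We use two known facts on these operators. First
\cite[Proposition 2.2]{MMR1}, there is a smooth function $P$, all of whose derivatives of
positive order are $O(e^{-3|y|/4})$, such that
\begin{equation}\label{P}
(LP)'=\Lambda Q,\quad P(+\infty)=0,\quad P(-\infty)=\tfrac12\textstyle\int Q,\quad
(P,Q)=\tfrac1{16}\big(\int Q\big)^2 .
\end{equation}
Second (\cite{MM00}, and \cite[Lemmas 2.1 and 3.4]{MMR1}), there is $\mu\in(0,\frac14]$ such
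that, for every $z\in H^1$ orthogonal to $Q$, $\Lambda Q$ and $y\Lambda Q$,
\begin{equation}\label{coer}
\begin{gathered}
(Lz,z)\ge2\mu\|z\|_{H^1}^2,\\
\int\big(3z_y^2+z^2-5Q^4z^2+20yQ'Q^3z^2\big)\ge2\mu\|z\|_{H^1}^2 .
\end{gathered}
\end{equation}
We set
$$
\gamma=\frac{\|Q\|^2}{(P,Q)}=\frac{16\int Q^2}{(\int Q)^2}.
$$

With $Q_b=Q+bP$, we decompose a function $u\in H^1$ as
\begin{equation}\label{dec}
\begin{gathered}
v(y):=\la^{1/2}u(\xi+\la y)=Q_b(y)+w(y),\\
(w,Q)=(w,\Lambda Q)=(w,y\Lambda Q)=0 .
\end{gathered}
\end{equation}
The remainder $w$ is bounded but need not vanish at $-\infty$. We put $e=w^2+w_y^2$ and
$$
\delta=|b|+\|w\|_{L^\infty}+\|w_y\|,\qquad D=\int e(y)\exp(-|y|/10)\,dy,\qquad
p=\frac b{\la^2}.
$$
The matrix of the inner products of $P,\Lambda Q,Q'$ with $Q,\Lambda Q,y\Lambda Q$ is
triangular, with diagonal $(P,Q),\|\Lambda Q\|^2,\|\Lambda Q\|^2$. By the implicit function
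theorem, when $\delta$ is small, $(\la,\xi,b)$ is locally a smooth function of $u$, and
\eqref{dec} can be continued along a continuous path of $H^1$ as long as $\delta$ remains
small.

The Lyapunov functional depends on two constants $A\gg B\gg1$. Let
$$
\omega(x)=\big(1+\log(1+\exp x)\big)^4,\qquad\theta(y)=1+\tanh\frac yA,\qquad
\zeta(y)=\mu\tanh\frac yB,
$$
and
$$
F=\int\Om\,\big(w_y^2+(1+\zeta)w^2-2G\big)\,dy,\qquad
\Om(y)=\theta(y)\frac{\omega(\xi+\la y)}{\omega(\xi)},
$$
where $G=\frac16\big((Q_b+w)^6-Q_b^6-6Q_b^5w\big)$. The rescaled time is given by
$ds=dt/\la^3$. The result of this section is the following.

\begin{Theorem}\label{tmod}
There are positive constants $A,B,c,C,\delta_0$ with the following property. Let
$0\le\vep\le1$, and assume that on a stochastic interval $u^\vep$ has the decomposition
\eqref{dec}, with
$$
\delta\le\delta_0,\qquad\la\le\delta_0,\qquad\xi\ge1,\qquad
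\|u^\vep\|^2\le\|Q\|^2+\delta_0 .
$$
Write $H=H(u^\vep)$, and let $d\tilde W=\sum_j\phi_j(\xi)d\beta_j$, which defines a standard
Brownian motion. Then, on this interval,
\begin{equation}\label{static}
c\int\Om e\le F\le C\int\Om e,\qquad D\le CF,\qquad\delta^4\le C(\la^2|H|+|b|+D),
\end{equation}
the parameters satisfy
\begin{align}
d\log\la&=\big(-b+O(\sqrt D+b^2)\big)ds+O(\vep^2)dt+d\M(\vep),\label{ela}\\
d\xi&=\la\big(1+O(\sqrt D+b^2)\big)ds+O(\vep^2)dt+d\M(\vep),\label{exi}\\
\la^2dp&=\vep\gamma\,d\tilde W+O(D+|b|\sqrt D+|b|^3)ds\notag\\
&\qquad+O(\vep^2)dt+d\M(\vep\delta+\vep\la),\label{ep}\\
\la^2dH&=-\vep\|Q\|^2d\tilde W+O(\vep^2)dt+d\M(\vep\delta+\vep\la),\label{eH}
\end{align}
and the drift of the semi-martingale $\omega(\xi)F$ is at most
\begin{equation}\label{lyap}
\omega(\xi)\Big[\big(-cD+2b_-F+C(\sqrt D+\Gamma)F+Cb^4\big)ds+C\vep^2(1+F)dt\Big],
\end{equation}
where $\Gamma=b^2+\la^3+\delta^4(|b|+\la/\xi)$.
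\end{Theorem}

The constant $\delta_0$ is universal, and we take $\alpha_0$ so small that
$\|u_0\|^2\le\|Q\|^2+\delta_0/2$. Note that the weight $\omega$ is fixed in the original
variable. As the soliton advances, the relative weight of the radiation left behind
decreases, and this replaces the exponential decay used in \cite{dBD09}.

We first settle the Cauchy problem. Let $H^k_\omega$ be the Sobolev space associated with the
measure $\omega(x)dx$.

\begin{Lemma}\label{cauchy}
Equation \eqref{eq} has a unique maximal adapted solution with paths in
$C([0,T^\vep);H^k_\omega)$ for all $k$. Almost surely on $\{T^\vep<\infty\}$, $\|u^\vep_x\|$
is unbounded on $[0,T^\vep)$. If $t_0<T$, then as $\vep\to0$, $\Pr(T^\vep>t_0)\to1$ and
$u^\vep\to u^0$ in probability in $C([0,t_0];H^k_\omega)$. Finally, for $\vep=0$, a weak
solution in $L^\infty(I;H^1)$, with $I$ a bounded interval, is determined by its value at one
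time.
\end{Lemma}

\noindent
{\em Proof.}
Let $\St(I)=L^5_x(\R;L^{10}_t(I))$. We use the linear estimate (see \cite{KPV}, \cite{KKSV})
$$
\Big\|e^{-t\p_x^3}h+\p_x\int_0^te^{-(t-t')\p_x^3}f\,dt'\Big\|_{\St\cap L^\infty_tL^2_x}
\le C\big(\|h\|+\|f\|_{L^1_xL^2_t}\big).
$$
If $M:[0,a]\to L^2$ vanishes at $0$ and has H\"older seminorm $[M]$ of order $1/3$, then
\begin{equation}\label{hold}
\|e^{-t\p_x^3}M(t)\|_{\St(0,a)}\le Ca^{1/3}[M].
\end{equation}
Indeed, the difference of two consecutive dyadic step approximations of $M$ produces $2^n$
free waves with disjoint time supports, each of $L^2$ norm at most $(2^{-n}a)^{1/3}[M]$.
The fifth power of the norm of $\St$ is subadditive over disjoint time intervals, and
$\sum2^{n/5-n/3}<\infty$. We apply \eqref{hold} to $M(t)=\int_0^te^{t'\p_x^3}(u\,dW)$ and to
its space derivatives. Since $\sum_j\|u\phi_j\|_{H^k}^2\le C_k\|u\|_{H^k}^2$, the Burkholder
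and Kolmogorov inequalities give, for $m\ge8$,
$$
\E\Big\|\p_x^k\int_0^te^{-(t-t')\p_x^3}(u\,dW)\Big\|^m_{(\St\cap L^\infty_tL^2_x)(0,a)}
\le C_{k,m}a^{m/2}\,\E\sup_{[0,a]}\|u\|_{H^k}^m .
$$

As in \cite{dBD99}, we multiply $u^5$ by a Lipschitz function of $\|u\|_{\St(0,t)}$, equal to
$1$ on $[0,\eta]$ and to $0$ on $[2\eta,\infty)$. The truncated nonlinearity is Lipschitz from
$\St$ to $L^1_xL^2_t$ with constant $C\eta^4$, so that the mild equation is solved by
contraction when $\eta$ and $a$ are small. Regularity propagates by induction on $k$, after
a subdivision of $[0,a]$, because
$$
\|\p_x^k(u^5)\|_{L^1_xL^2_t}\le5\|u\|_\St^4\|\p_x^ku\|_\St+C_k\sum_{j<k}\|\p_x^ju\|_\St^5 .
$$
We restart at time $a$, or earlier if the norm in $\St$ reaches $\eta$. This gives a unique
maximal solution, continuous in every $H^k$, with $\|u\|_{\St(0,T^\vep)}=\infty$ if
$T^\vep<\infty$. On the other hand, if $u$ is bounded in $H^1$ on a bounded interval, then
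$(u^5)_x\in L^\infty_tL^2_x$ and the mild equation shows that $u\in\St$. This proves the last
assertion. It also proves the blow-up criterion, since $\|u\|$ is a.s. bounded on bounded
intervals by \eqref{kato} below with $\chi=1$. The convergence to $u^0$ in $H^k$ follows from
the same estimates, on finitely many short intervals on which $\|u^0\|_\St\le\eta/2$.

For smooth $\chi$, bounded together with its derivatives, the It\^o formula gives
\begin{equation}\label{kato}
d\!\int u^2\chi=\int\Big(-3u_x^2\chi'+u^2\chi'''+\frac53u^6\chi'+\vep^2u^2\chi\Big)dt
+2\vep(u^2\chi,dW).
\end{equation}
Take $\chi=(\omega^{-1/4}+1/n)^{-10}$, for which $\chi'\ge0$ and $\chi'+|\chi'''|\le C\chi$
uniformly in $n$. Until $\|u\|_{H^1}$ reaches a level $R$, the process
$\exp(-C_Rt)\int u^2\chi$ is a nonnegative supermartingale. Letting $n\to\infty$, we see that
the supremum of $\int\omega^{5/2}u^2$ over a bounded interval, up to that time, is bounded in
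probability uniformly in $\vep$. The assertions in $H^k_\omega$ follow by interpolation with
the unweighted norms. \hfill$\square$

\medskip
\noindent
{\em Proof of Theorem \ref{tmod}.}
All the quantities involved are smooth functions of $u\in H^1_\omega$, and $u^\vep$ is a
semi-martingale in that space. The drift of each of them is thus its derivative along the
deterministic flow, denoted by a subscript $s$, plus an It\^o correction. We choose $B$ large,
then $A$ large, then $\delta_0$ small. Constants which depend on $A$ and $B$ are written $C_A$.

\smallskip
{\em Step 1: proof of \eqref{static}.}
We have $0<\omega'\le4\omega$, $|\omega''|+|\omega'''|\le C\omega'$, and
$\omega'(x)\le4\omega(x)/x$ for $x>0$. Write $\Om'=\Om_1+\Om_2$, where the derivative falls on
$\theta$ in $\Om_1$ and on $\omega$ in $\Om_2$. Both terms are positive, $\Om(0)=1$, and for
$\la\le1/(4A)$,
\begin{equation}\label{weights}
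\begin{gathered}
\Om'\le\frac CA\Om,\quad|\Om''|\le\frac CA\Om',\quad
|\Om'''|\le\frac C{A^2}\Om_1+C\la^2\Om_2,\quad\Om_2\le4\la\Om,\\
\Om_2\le\frac\Om A\le\Om_1\ \hbox{ for }y<0,\qquad
\Om_2\le\frac{4\la}\xi\Om\ \hbox{ for }y>0,\\
\Om_1+\Om\zeta'\le C\exp(-|y|/A).
\end{gathered}
\end{equation}
The function $z=\Om^{1/2}w$ satisfies the orthogonality conditions up to $O(\|z\|/A)$, and
$F=(Lz,z)+\int\zeta z^2+O(A^{-1}+\delta)\|z\|_{H^1}^2$. As $|\zeta|\le\mu$, the bounds on $F$
follow from \eqref{coer}. Since $|G|\le C(Q^4+\delta^4)w^2$, we also have
\begin{equation}\label{grad}
\int\Om w_y^2\le F+CD .
\end{equation}
Next, $h=v-Q$ satisfies $\|h\|^2=\|u^\vep\|^2-\|Q\|^2-2b(P,Q)\le C\delta_0$. Expanding the
energy at $Q$, where $H(Q)=0$ and $H'(Q)=-Q$, we get
$$
\la^2H=H(Q+h)\ge-b(P,Q)+\tfrac12\|h_y\|^2-C(D+b^2)-C\|h\|^4\|h_y\|^2 .
$$
Hence $\|h_y\|^2\le C(\la^2|H|+|b|+D)$. The bound on $\delta$ follows, using
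$\|h\|_{L^\infty}^2\le\|h\|\|h_y\|$.

\smallskip
{\em Step 2: the parameters along the deterministic flow.}
Set $\kappa=\la_s/\la$, $m_1=\kappa+b$, $m_2=\xi_s/\la-1$, $f=(Q_b+w)^5-Q_b^5$ and
$g=-w_{yy}+w-f$. By \eqref{P},
\begin{equation}\label{ew}
w_s=g_y+\kappa\Lambda w+m_2w_y+m_1\Lambda Q_b+m_2Q_b'-b_sP+R_b,
\end{equation}
with $R_b=-b^2\Lambda P-(Q_b^5-Q^5-5bQ^4P)'$. Integrations by parts give
$$
(\Lambda P,Q)=-(P,(LP)')=\tfrac12P(-\infty)^2+10\int Q^3Q'P^2,
$$
so that $(R_b,Q)=-2b^2(P,Q)+O(|b|^3)$. The inner products of \eqref{ew} with $\Lambda Q$ and
$y\Lambda Q$ yield $|m_1|+|m_2|\le C(\sqrt D+b^2+|b_s|)$. Since $LQ'=0$, the inner product
with $Q$ yields
$$
|b_s+2b^2|\le C\big(D+|b|\sqrt D+|b|^3+(|m_1|+|m_2|)(\sqrt D+|b|)\big).
$$
Therefore
\begin{equation}\label{moddet}
|m_1|+|m_2|\le C(\sqrt D+b^2),\qquad|b_s+2b^2|\le C(D+|b|\sqrt D+|b|^3).
\end{equation}
As $\la^2p_s=b_s+2b^2-2bm_1$, we have obtained the terms in $ds$ of \eqref{ela}--\eqref{ep}.

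\smallskip
{\em Step 3: the functional along the deterministic flow.}
Let
$$
\DD=\int(\Om_1+\Om\zeta')e,\qquad\hbox{so that}\quad D\le CB\,\DD,
$$
and let $J=\Om g-\Om'w_y+\Om\zeta w$ be half the derivative of $F$ with respect to $w$.
With $a(y)=m_2+\kappa y$, the derivative of $\theta(y)\omega(\xi+\la y)$ with respect to $s$ is
$\omega(\xi)(1+a)\Om_2$. Thus $(\omega(\xi)F)_s=\omega(\xi)(I_1+I_2+I_3)$, where
\begin{align*}
I_1&=2(J,g_y)+\int\Om_2\big(w_y^2+(1+\zeta)w^2-2G\big),\\
I_2&=2(J,aw_y+\tfrac\kappa2w)+\int a\,\Om_2\big(w_y^2+(1+\zeta)w^2-2G\big),\\
I_3&=2(J,m_1\Lambda Q_b+m_2Q_b'-b_sP+R_b)-2b_s\int\Om P(f-5Q_b^4w).
\end{align*}

We integrate by parts, using $G_y=fw_y+Q_b'(f-5Q_b^4w)$, and obtain
\begin{align*}
I_1={}&-3\int\Om'\big(w_{yy}^2+(1+\zeta)w_y^2\big)-\int\Om_1\big(w_y^2+(1+\zeta)w^2\big)\\
&-\int\Om\zeta'\big(3w_y^2+w^2-2wf+2G\big)-2\int\Om\zeta Q_b'(f-5Q_b^4w)\\
&+\int\Om'''w_y^2+\int\big(\Om(1+\zeta)\big)'''w^2\\
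&+\int\Om'\big(2wf-4w_{yy}f-f^2+2\zeta(wf-G)\big)-2\int\Om''w_yf-2\int\Om_2G .
\end{align*}
Put $z=\Om^{1/2}w/\cosh(y/B)$. The second line is $-\mu/B$ times the second quadratic form of
\eqref{coer} at $z$, up to $O(B^{-2}+\delta)\|z\|_{H^1}^2$. As $z$ satisfies the orthogonality
conditions up to $O(\|z\|/B)$, this line is at most $-c\int\Om\zeta'e$, with $c$ independent of
$A$ and $B$. By \eqref{weights}, the third line is at most
$$
CA^{-2}\int\Om'w_y^2+CB^{-2}\DD+C\la^3F .
$$
Since $|f|\le C(Q^4+\delta^4)|w|$, the fourth line is at most
$\int\Om'(w_{yy}^2+w_y^2)+C\int\Om'(Q^4+\delta^4)w^2$, and by \eqref{weights} the last integral
is $O(D/A+\delta^4\DD+\delta^4\la F/\xi)$. Consequently
\begin{equation}\label{I1}
I_1\le-c\,\DD+C(\la^3+\delta^4\la/\xi)F,
\end{equation}
again with $c$ independent of $A$ and $B$.

In $I_2$ the terms containing $\Om_2$ cancel, and
\begin{align*}
I_2={}&2\kappa\int\Om w_y^2-\int a\,\Om_1\big(w_y^2+(1+\zeta)w^2-2G\big)-\int a\,\Om\zeta'w^2\\
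&+\kappa\int\Om(2G-wf)+2\int a\,\Om Q_b'(f-5Q_b^4w).
\end{align*}
By \eqref{grad} and \eqref{moddet}, the first term is at most
$2b_-(F+CD)+C(\sqrt D+b^2)F$. In the next two terms, the region $|y|\le|\kappa|^{-1/2}$
contributes $O(\delta^{1/2}\DD)$. By the last bound of \eqref{weights}, its complement
contributes at most $C_A\kappa^4\le C_A(b^4+D^2)$. The second line is
$O(\delta D+|\kappa|\delta^4F)$. Hence
\begin{equation}\label{I2}
I_2\le2b_-F+C(\sqrt D+b^2+|b|\delta^4)F+C_A(\delta^{1/2}\DD+b^4).
\end{equation}

For $I_3$, note that $Lw+\mu yw/B$ is orthogonal to $\Lambda Q$ and to $Q'$. This follows from
\eqref{dec}, since $yQ'=\Lambda Q-Q/2$. As $\zeta-\mu y/B=O(|y|^3/B^3)$, we deduce that
$$
|(J,\Lambda Q)|+|(J,Q')|\le C(A^{-1}+B^{-3}+\delta)\sqrt D .
$$
The remaining function $b(m_1\Lambda P+m_2P')-b_sP+R_b$ and its derivative are bounded by
$C(D+b^2)\min(1,\exp(-y/2))$. Since $\Om\le A\Om_1$ for $y<0$, its inner product with $J$ is at
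most $C_A(D+b^2)\sqrt\DD$, and the last term of $I_3$ is at most $C_A\delta\DD$. Thus
\begin{equation}\label{I3}
I_3\le\big(C(BA^{-1}+B^{-2})+C_A\delta\big)\DD+C_Ab^4 .
\end{equation}
The sum of \eqref{I1}, \eqref{I2} and \eqref{I3} gives the term in $ds$ of \eqref{lyap}.

\smallskip
{\em Step 4: the contribution of the noise.}
For a variation $h$ of $u$, put $\tilde h=\la^{1/2}h(\xi+\la\,\cdot)$ and
$n(h)=\int|\tilde h|\exp(-|y|/2)$. In the orthogonality conditions, $\la$ and $\xi$ can be moved
onto the test functions. By the implicit function theorem and scaling, the first and second
derivatives of $\log\la$, $\xi$ and $b$ in the direction $h$ are then $O(n(h))$ and
$O(n(h)^2)$. Since $\sum_jn(u\phi_j)^2\le C$, we get \eqref{ela} and \eqref{exi}.

Differentiating $(w,Q)=0$, we find that the derivative of $b$ in the direction $h$ is
$(\tilde h,Q)/(P,Q)+O(\delta\,n(h))$. Moreover
$\sum_j|\phi_j(\xi+\la y)-\phi_j(\xi)|^2\le C\la^2y^2$. The martingale part of $db$ is therefore
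$\vep\gamma\,d\tilde W+d\M(\vep\delta+\vep\la)$, which gives \eqref{ep}. In the same way,
$\la^2$ times the derivative of $H$ in the direction $u\phi_j$ equals
$$
\int(v_y^2-v^6)\phi_j(\xi+\la y)+\la\int vv_y\phi_j'(\xi+\la y).
$$
As $\int(Q'^2-Q^6)=-\|Q\|^2$, this differs from $-\|Q\|^2\phi_j(\xi)$ by a sequence whose
square sum is $O((\delta+\la)^2)$. The It\^o correction of $H$ is $O(\vep^2\la^{-2})dt$, and
\eqref{eH} follows.

Finally, we write $\omega(\xi)F$ as an integral in $x$, and regard it as a function of the
independent variables $u,\la,\xi,b$. The operators $\la\p_\la$, $\la\p_\xi$ and $\p_b$ then act
only on $\theta$, $\zeta$, the profiles and explicit powers of $\la$, and never on $u$ or
$\omega$. Hence the derivatives of order at most two with respect to these operators and to
the directions $u\phi_j$, summed in $j$ as in the It\^o formula, are bounded by
$$
C_A\,\omega(\xi)\Big(1+\int\Om\,(1+y_-^2)\,e\Big)\le C_A\,\omega(\xi)(1+F).
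$$
Here we used $\delta\le1$ and the exponential decay of $\Om$ at $-\infty$. Together with the
above bounds on the derivatives of the parameters, this gives the term in $dt$ of
\eqref{lyap}. \hfill$\square$

\section{A limit theorem for the collapse}

Let $(\Psi,\Pi)$ solve \eqref{limit}, and let $Z$ be the first positive zero of $\Psi$. Almost
surely $Z<\infty$ and $\Pi(Z)<0$; these classical facts are recalled in Section 4. We now
prove the main result.

\begin{Theorem}\label{main}
Let $u_0\in{\mathcal B}\cap H^\infty$, and let $T$ and $\ell$ be as in \eqref{rate}. Then, for
every $T_1>T$,
$$
\lim_{\vep\downarrow0}\Pr(T^\vep>T_1)=1 .
$$
Moreover, the following convergences hold jointly in law as $\vep\downarrow0$:
\begin{align*}
(\gamma\vep)^{2/3}\sup_{t\le T_1}\|u_x^\vep(t)\|&\longrightarrow
\ell\,\|Q'\|\max_{[0,Z]}\Psi,\\
H(u^\vep(T_1))-H(u_0)&\longrightarrow
\frac\ell{16}\Big(\int Q\Big)^2\big(1+|\Pi(Z)|\big).
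\end{align*}
\end{Theorem}

Note that the limits do not depend on the correlation function $q$, and depend on $u_0$ only
through $\ell$.

The proof has three steps. We first follow the deterministic solution up to a time $t_0$ close
to $T$, and estimate the remainder from $t_0$ to an exit time. We then compare the parameters
with the solution of \eqref{limit}, and show that at the exit time the soliton has spread
again. In the last step we continue the solution up to $T_1$.

\subsection{Estimates up to the exit time}

We need the following properties of the deterministic solution $u^0$, taken from
\cite[Theorem 1.1, Proposition 4.1 and Lemma 4.3]{MMR1}. For $t$ close to $T$, $u^0$ has the
decomposition \eqref{dec}, and as $t\uparrow T$,
\begin{equation}\label{det1}
\la\sim\ell(T-t),\qquad\la\xi\to\frac1\ell,\qquad p\to\ell,\qquad\delta\to0,\qquad
\int^T\frac D{\la^2}\,\frac{dt}{\la^3}<\infty .
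\end{equation}
Moreover there is $u^*\in L^2$ such that
\begin{equation}\label{det2}
u^0(t)-\la^{-1/2}Q\big((\cdot-\xi)/\la\big)\to u^*\quad\hbox{in }L^2 .
\end{equation}
The orthogonality conditions of \cite{MMR1} are those of \eqref{dec}, but $P$ is cut off there
in the region $y<-|b|^{-3/4}$. This changes the parameters and the local norms only by terms
which are exponentially small in $|b|^{-3/4}$, and does not affect \eqref{det1} or
\eqref{det2}.

\begin{Lemma}\label{ldet}
For the solution $u^0$, the quantity $\omega(\xi)F$ remains bounded as $t\uparrow T$.
\end{Lemma}

\noindent
{\em Proof.}
We use \eqref{lyap} with $\vep=0$. Near $T$ we have $b>0$, and by \eqref{static} and
\eqref{det1} the functions $\Gamma$ and $\omega(\xi)b^4$ are integrable with respect to $ds$.
Furthermore,
$$
\int^t\sqrt D\,ds\le\Big(\int^t\frac D{\la^2}ds\Big)^{1/2}\Big(\int^t\la^2ds\Big)^{1/2}
\le C|\log\la(t)|^{1/2}.
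$$
By the Gronwall lemma, $\omega(\xi)F\le C\exp(C|\log\la|^{1/2})$, so that $F\le\la^3$ near $T$
and $\int F\,ds<\infty$. We now write $C\sqrt DF\le cD+C'F^2$ in \eqref{lyap} and apply the
Gronwall lemma once more. \hfill$\square$

\medskip
Fix a large constant $K$ and a time $t_0$ close to $T$. Let $\la_0$ be the value of $\la$ for
$u^0(t_0)$, and set
$$
X=(\gamma\vep)^{-2/3}.
$$
We say that a random variable $Y$ is $o(1)$ if
$\lim_{t_0\uparrow T}\limsup_{\vep\to0}\Pr(|Y|>a)=0$ for each $a>0$, with $K$ fixed. An event
is negligible if its indicator function is $o(1)$. Constants $C_K$ do not depend on $t_0$ or
$\vep$, and we assume that $K\la_0\le1$.

By Lemma \ref{cauchy}, with probability tending to one as $\vep\to0$, $u^\vep(t_0)$ exists and
has the decomposition \eqref{dec}, with $\log\la$, $\xi$, $p$, $\delta$, $H$, $\|u^\vep\|^2$ and
$\omega(\xi)F$ within $\la_0$ of their deterministic values. From now on we condition on this
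event, which depends only on the noise before $t_0$. For $t\ge t_0$ we define
$$
r(t)=\xi(t_0)+\int_{t_0}^t\la\,ds,\qquad
\psi(t)=\frac1{\la(t_0)}\exp\Big(\int_{t_0}^tb\,ds\Big).
$$
These are differentiable substitutes for $\xi$ and $1/\la$. They satisfy
\begin{equation}\label{rpsi}
dt=\la^2dr,\qquad d\psi=(\la\psi)\,p\,dr,\qquad\psi(t_0)/r(t_0)=\ell+o(1).
\end{equation}
Let $\tau$ be the first time after $t_0$ at which one of the following inequalities fails:
\begin{gather}
\la<2\la_0,\label{c1}\\
r<KX,\quad|p|<K,\quad t-t_0<K\la_0,\quad
\Big|\log\frac r{r(t_0)}-\int_{t_0}^tb_+ds\Big|<K,\label{c2}\\
\begin{gathered}
F<\la^3,\qquad|\xi-r|+|\log(\la\psi)|<1,\qquad|H|<1/\la_0,\\
\delta<\delta_0,\qquad\|u^\vep\|^2<\|Q\|^2+\delta_0 .
\end{gathered}\label{c3}
\end{gather}
They all hold at $t_0$, by \eqref{det1} and Lemma \ref{ldet}, and Theorem \ref{tmod} applies on
$[t_0,\tau]$.

On this interval, $\exp(\int b_+ds)$ is comparable to $\la_0r$. It follows that
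$V=\omega(\xi)\exp(-4\int_{t_0}^tb_-ds)$ and $\la$ satisfy
\begin{equation}\label{V}
C_K^{-1}\la^{-4}\le V\le C_K\la^{-4},\qquad\la^{-1}\le C_Kr\le C_KKX .
\end{equation}
In particular $u^\vep$ is bounded in $H^1$ there, so that $\tau<T^\vep$. From \eqref{V} and
\eqref{static} we also obtain
\begin{equation}\label{qv}
\vep^2\int_{t_0}^\tau\frac{dt}{\la^4}=\vep^2\int\frac{dr}{\la^2}\le C_K\vep^2X^3\le C_K,
\qquad\delta^4\le C\frac{\la^2}{\la_0}\le C\la .
\end{equation}

\begin{Proposition}\label{pexit}
We have
\begin{equation}\label{small}
\E\int_{t_0}^\tau\Big(\sqrt D+\frac D{\la^2}\Big)ds\le C_K\la_0 .
\end{equation}
The event that one of the inequalities \eqref{c3} fails at time $\tau$ is negligible.
Moreover, uniformly on $[t_0,\tau]$,
\begin{equation}\label{reduced}
\begin{gathered}
\xi=r+o(1),\qquad\la\psi=1+o(1),\\
p=\ell+\vep\gamma\int_{t_0}^t\la^{-2}d\tilde W+o(1),\qquad H=H(u_0)+(P,Q)(\ell-p)+o(1).
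\end{gathered}
\end{equation}
\end{Proposition}

\noindent
{\em Proof.}
On $[t_0,\tau]$ we have $|b|\le K\la^2$, and $\Gamma\le C_K\la^3$ by \eqref{V} and \eqref{qv}.
Since $F\le\la^3$, we also have $C\sqrt DF\le\frac c2D+C'\la^3F$. The exponential factor in $V$
absorbs the term $2b_-F$ of \eqref{lyap}, so that the drift of $VF$ is at most
$$
-\tfrac c2VD\,ds+C_K\big(VF+\la+\vep^2\la^{-4}\big)dt .
$$
The initial value of $VF$ is bounded by Lemma \ref{ldet}, and $\tau-t_0\le1$. We localize the
martingale part, and use \eqref{qv} with the lemmas of Gronwall and Fatou, to get
$$
\E\Big(\frac{F(\tau)}{\la(\tau)^4}+\int_{t_0}^\tau\frac D{\la^4}\,ds\Big)\le C_K .
$$
As $\la\le2\la_0$, the probability that $F(\tau)=\la(\tau)^3$ is at most $C_K\la_0$. The bound
\eqref{small} follows as well, because $\sqrt D\le D\la^{-3}+\la^3$ and
$\int\la^3ds=\tau-t_0\le K\la_0$.

The integrals of $b^2$ and $|b|^3\la^{-2}$ with respect to $ds$ are at most $C_K\la_0^2$, and
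$\vep^2\int\la^{-2}dt\le\vep^2KX$. By \eqref{qv}, the martingales
$\int\la^{-2}d\M(\vep\delta+\vep\la)$ have quadratic variation at most $C_K\la_0^{1/2}$.
Hence \eqref{reduced} follows from \eqref{ela}--\eqref{eH}, \eqref{small} and the Doob
inequality. Outside a negligible event, \eqref{reduced} shows that the second and third
inequalities of \eqref{c3} hold at time $\tau$. The fourth holds by \eqref{qv}, and the last
by \eqref{kato} with $\chi=1$. \hfill$\square$

\subsection{Convergence of the modulation parameters}

We take $\rho=(r-r(t_0))/X$ as a new time, denote by $\rho_\tau\le K$ its value at $\tau$, and
set
$$
\Psi^\vep=\frac\psi{\ell X},\qquad\Pi^\vep=\frac p\ell,\qquad
\beta=X^{-1/2}\int_{t_0}^t\la^{-1}d\tilde W .
$$
The quadratic variation of $\beta$ is $\rho$. After extending it beyond $\rho_\tau$ by
independent increments, $\beta$ is thus a standard Brownian motion in the time $\rho$. Let
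$(\Psi,\Pi)$ be the corresponding solution of \eqref{limit}.

The processes $\Psi^\vep$, $\Pi^\vep$ and $(\la\psi)^{\pm1}$ are bounded by $C_K$, and
$\vep\gamma X^{3/2}=1$. Therefore \eqref{rpsi} and \eqref{reduced} give
$$
\Psi^\vep(\rho)=\int_0^\rho\Pi^\vep d\rho'+e_1(\rho),\qquad
\Pi^\vep(\rho)=1+\int_0^\rho\Psi^\vep d\beta+e_2(\rho),
$$
where $e_1,e_2$ are continuous, adapted, and uniformly $o(1)$ on $[0,\rho_\tau]$. We subtract
\eqref{limit} and stop when $|e_1|+|e_2|$ reaches $1$. The Doob inequality and the Gronwall
lemma then yield
\begin{equation}\label{conv}
\sup_{\rho\le\rho_\tau}\big(|\Psi^\vep-\Psi|+|\Pi^\vep-\Pi|\big)=o(1).
\end{equation}

For an integer $N$, let ${\mathcal E}_N$ be the event on which $2/N<Z<N$ and
\begin{gather*}
|\Pi|\le N\ \hbox{ on }[0,Z+\tfrac1N],\qquad\tfrac12\le\Pi\le2\ \hbox{ on }[0,\tfrac1N],\\
\Psi\ge N^{-2}\ \hbox{ on }[\tfrac1N,Z-\tfrac1N],\qquad
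\Pi\le-\tfrac1N\ \hbox{ on }[Z-\tfrac1N,Z+\tfrac1N].
\end{gather*}
Its probability depends only on $N$. It tends to one as $N\to\infty$, since $0$ and $Z$ are
simple zeros of the $C^1$ function $\Psi$.

\begin{Proposition}\label{pbounce}
Let $N$ be given and let $K$ be large enough, depending on $N$. There is an event
${\mathcal G}\subset{\mathcal E}_N$, with ${\mathcal E}_N\setminus\mathcal G$ negligible, on
which $\la(\tau)=2\la_0$, $\xi(\tau)\ge X/N$, $\min_{[t_0,\tau]}\la\le C_N/X$, and
\begin{equation}\label{values}
\begin{gathered}
\frac{\xi(\tau)}X=Z+o(1),\qquad
\frac1X\sup_{[t_0,\tau]}\|u^\vep_x\|=\ell\|Q'\|\max_{[0,Z]}\Psi+o(1),\\
H(u^\vep(\tau))=H(u_0)+\ell(P,Q)\big(1+|\Pi(Z)|\big)+o(1).
\end{gathered}
\end{equation}
\end{Proposition}

\noindent
{\em Proof.}
Let $\mathcal G$ be the part of ${\mathcal E}_N$ on which \eqref{c3} holds at time $\tau$ and
the errors in \eqref{rpsi}, \eqref{reduced} and \eqref{conv} are less than a small constant
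depending on $N$ and $\ell$. On this event $\rho_\tau<Z+1/N$, because $\Psi^\vep$ is positive
while $\Psi(Z+1/N)\le-N^{-2}$. We cut $[0,\rho_\tau]$ into at most three parts. The constants
below do not depend on $K$.

For $\rho\le1/N$, we have $b>0$, and both $d\psi/dr$ and $\psi/r$ lie in $[\ell/4,4\ell]$.
Hence
$$
\int b_+ds=\log\frac\psi{\psi(t_0)}=\log\frac r{r(t_0)}+O(1),
$$
and the time spent in this part is $\int\la^2dr\le C\la_0$.

For $1/N\le\rho\le Z-1/N$, we have $\la\le C_N/X$. Hence $\int|b|ds=\int|p|\la\,dr$ and the
variation of $\log r$ are at most $C_N$, and the time spent is at most $C_N/X$.

For $\rho\ge Z-1/N$, we have $p\le-\ell/(2N)$, so that $b_+=0$. The variation of $\log r$ is at
most $\log3$. The time spent is at most $C_N\int\psi^{-2}|d\psi|\le C_N\la_0$, since $\psi$
decreases and $\la\le2\la_0$.

Thus \eqref{c2} still holds at time $\tau$ if $K$ is large, and the inequality which fails is
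\eqref{c1}. This cannot happen in the first part, where $\psi$ increases, nor in the second.
So $\rho_\tau$ lies in the third part. Now $\Psi^\vep(\rho_\tau)=O(1/(\la_0X))$, so that
$\Psi(\rho_\tau)=o(1)$. As $\Pi\le-1/N$ near $Z$, we get $\rho_\tau=Z+o(1)$. Then
\eqref{values} follows from \eqref{reduced}, \eqref{conv} and
$\la\|u_x^\vep\|=\|Q'\|+O(\delta)$. \hfill$\square$

\subsection{Continuation after the exit time}

The mass of $u^\vep(\tau)$ is still above the threshold, so that \eqref{GN} does not apply. We
show that the spreading soliton has separated from the excess of mass, by a compactness
argument close to the study of the exit regime in \cite{MMR2}. By \cite[Theorem 1.3]{MMR2},
the $H^1$ solution of the deterministic equation with $\|u\|=\|Q\|$ which blows up in finite
time is unique up to symmetries, and its maximal interval is a half-line. Together with
\eqref{GN}, this gives:
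\begin{equation}\label{minimal}
\begin{gathered}
\hbox{a deterministic $H^1$ solution with $\|u\|\le\|Q\|$ which blows up at a finite}\\
\hbox{negative time satisfies $\|u\|=\|Q\|$ and exists for all positive times.}
\end{gathered}
\end{equation}
In the next two statements $N$, $K$ and $t_0$ are fixed, with $t_0+K\la_0<T_1$, and only $\vep$
tends to zero.

\begin{Lemma}\label{lmass}
As $\vep\to0$,
${\bf 1}_{\mathcal G}\big(\int_{x>\sqrt X}u^\vep(\tau)^2dx-\|Q\|^2\big)_+$ tends to zero in
probability.
\end{Lemma}

\noindent
{\em Proof.}
Let $\chi_R=\chi(\cdot/R)$, where $\chi$ is smooth and nondecreasing, equal to $0$ on
$(-\infty,1]$ and to $1$ on $[2,\infty)$. For $R$ large, \eqref{det2} provides
$t_1\in(t_0,T)$ at which the deterministic solution satisfies
$$
\xi(t_1)>4R,\qquad\int u(t_1)^2\chi_R<\|Q\|^2+\int(u^*)^2\chi_R+\frac1R .
$$
By Lemma \ref{cauchy}, $u^\vep$ satisfies the same inequalities with probability tending to
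one. We may also assume that $\tau>t_1$ on $\mathcal G$, since $\xi(\tau)\ge X/N$ there.

On $[t_1,\tau]$ we have $\xi\ge3R$, because $r$ increases and $|\xi-r|\le1$. By \eqref{qv}, on
the support of $\chi_R'$,
$$
|u^\vep|\le\la^{-1/2}\big(Q(R/\la)+C\delta\big)\le C\la_0^{-1/4}.
$$
Hence, by \eqref{kato}, $\int(u^\vep)^2\chi_R$ increases between $t_1$ and $\tau$ by at most
$C/(\la_0R)$, up to a term which tends to zero in probability. Since $\sqrt X>2R$ for small
$\vep$ and $R$ is arbitrary, the lemma follows. \hfill$\square$

\medskip
Let $\tau'$ be the minimum of $T_1$ and of the first time after $\tau$ at which
$\|u_x^\vep\|\ge\vep^{-1/10}$. By Lemma \ref{cauchy}, $\tau'<T^\vep$. The It\^o formula shows
that
\begin{equation}\label{errors}
\begin{gathered}
\sup_{t\le\tau'}\big|\|u^\vep(t)\|^2-\|u_0\|^2\big|,\qquad
\sup_{t\le\tau'}\Big\|\vep\int_0^tu^\vep dW\Big\|,\\
\sup_{\tau\le t\le\tau'}|H(u^\vep(t))-H(u^\vep(\tau))|
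\end{gathered}
\end{equation}
tend to zero in probability. For the last quantity we use that, as long as the mass is
bounded, the drift and the quadratic variation of $H$ on $[\tau,\tau']$ are
$O(\vep^{2-4/10})$.

\begin{Proposition}\label{pcont}
The probability of ${\mathcal G}\cap\{\tau'<T_1\}$ tends to zero with $\vep$.
\end{Proposition}

\noindent
{\em Proof.}
Otherwise, we can choose $\vep_n\to0$ and sample paths in ${\mathcal G}\cap\{\tau'<T_1\}$ along
which the quantities in \eqref{errors} and in Lemma \ref{lmass} tend to zero. For these paths,
set
$$
u_n(t,x)=u^{\vep_n}(\tau+t,\xi(\tau)+x).
$$
Since $\la(\tau)=2\la_0$, the sequence $u_n(0)$ is bounded in $H^1$, and we may assume that it
converges weakly to some $U_0$. As $\xi(\tau)-\sqrt X\to\infty$, we have $\|U_0\|\le\|Q\|$. Let
$U$ be the maximal deterministic solution with $U(0)=U_0$.

Suppose that $t_n\to t_*$, and that $u_n$ is bounded in $H^1$ between $0$ and $t_n$, with
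$t_0\le\tau+t_n\le\tau'$. The stochastic integral in the equation tends to zero uniformly in
$L^2$, so that $u_n$ is asymptotically equicontinuous in $H^{-2}$. By local compactness, every
subsequence has a further subsequence which converges to a weak solution in $L^\infty_tH^1_x$
of the deterministic equation. By the uniqueness in Lemma \ref{cauchy},
\begin{equation}\label{weak}
U\hbox{ exists up to }t_*,\qquad u_n(t_n)\rightharpoonup U(t_*)\ \hbox{ in }H^1 .
\end{equation}

We first use this for negative times. Let $\la_1<\la_0$, and let $\tau+t_n$ be the last time
before $\tau$ at which $\la=\la_1$. It exists for large $n$ by Proposition \ref{pbounce}, and
$t_n\in[-1,0]$. On $[t_n,0]$ the sequence $u_n$ is bounded in $H^1$, and $\xi$ varies by at
most $2+\la_1^{-2}$. At the center of the soliton, $u_n(t_n)$ is at least
$\frac12\la_1^{-1/2}$. Along a subsequence, \eqref{weak} then gives
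$\|U(t_*)\|_{L^\infty}\ge\frac12\la_1^{-1/2}$ for some $t_*\in[-1,0]$. As $\la_1$ is arbitrary,
$U$ blows up at a finite negative time. By \eqref{minimal}, $\|U\|=\|Q\|$ and $U$ exists for all
$t\ge0$.

We now turn to positive times. Let $M>\sup_n\|\p_xu_n(0)\|$. Since $\tau'<T_1$, for large $n$
there is a first time $t_n\in[0,T_1]$ at which $\|\p_xu_n\|=M$. Along a subsequence
\eqref{weak} holds, and $h_n=u_n(t_n)-U(t_*)$ converges weakly to zero. Hence
$\|h_n\|^2\to\|u_0\|^2-\|Q\|^2\le\delta_0$ and, by the Brezis--Lieb lemma,
$$
H(u_n(t_n))-H(U(t_*))-H(h_n)\to0 .
$$
By \eqref{GN}, $H(U(t_*))\ge0$ and $H(h_n)\ge\frac14\|\p_xh_n\|^2$. Since
$\limsup H(u_n(t_n))\le1/\la_0$, we conclude that
$$
M^2=\|U_x(t_*)\|^2+\lim\|\p_xh_n\|^2\le\sup_{[0,T_1]}\|U_x\|^2+\frac4{\la_0}.
$$
The right hand side does not depend on $M$, which is a contradiction. \hfill$\square$

\medskip
\noindent
{\em End of the proof of Theorem \ref{main}.}
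On ${\mathcal G}\cap\{\tau'=T_1\}$ we have $T^\vep>T_1$. By Propositions \ref{pbounce} and
\ref{pcont}, letting $\vep\to0$ and then $t_0\uparrow T$, we get
$$
\liminf_{\vep\to0}\Pr(T^\vep>T_1)\ge\Pr({\mathcal E}_N).
$$
On the same event, $\|u_x^\vep\|/X$ tends to zero in probability, uniformly on $[0,t_0]$ and on
$[\tau,T_1]$, and so does $H(u^\vep(T_1))-H(u^\vep(\tau))$. By \eqref{values}, the two random
variables of the theorem therefore differ on ${\mathcal E}_N$ from the announced limits by
$o(1)$. Their laws do not depend on $t_0$, $K$ or $N$, and we conclude by letting
$N\to\infty$. \hfill$\square$

\section{Remarks on the limit equation}

The system \eqref{limit} is the equation $\Psi''=\dot\beta\,\Psi$, that is, the Schr\"odinger
equation with a white noise potential at energy zero, studied by Frisch and Lloyd \cite{FL} and
by Halperin \cite{Ha}. Its Wronskian is constant, so that $\Psi$ and $\Pi$ never vanish
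together. On $(0,Z)$ the ratio $Y=\Pi/\Psi$ solves
$$
dY=-Y^2d\rho+d\beta .
$$
This diffusion enters from $+\infty$, and $Z$ is the time at which it reaches $-\infty$. The
formula for the mean passage time of a one-dimensional diffusion gives
$$
\E Z=2\int_\R\int_y^\infty\exp\Big(\frac23(y^3-z^3)\Big)dz\,dy
=\sqrt{2\pi}\int_0^\infty\exp(-h^3/6)\frac{dh}{\sqrt h}<\infty .
$$
Hence $Z<\infty$ and $\Pi(Z)<0$ almost surely, as was used above. By \eqref{values}, the
soliton which escapes to infinity when $\vep=0$ spreads out near the point
$(\gamma\vep)^{-2/3}Z$.

This mechanism differs from that of \cite{BRZ}, where the It\^o correction of a large noise
acts as a damping. Here the terms of order $\vep^2$ play no role in the limit, and the collapse
is stopped by the oscillation of $\Psi$. In particular, passing to the Stratonovich product
only adds the drift $\frac12\vep^2u$ to \eqref{eq}. This drift is absorbed by the error terms
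of Theorem \ref{tmod}, and Theorem \ref{main} holds with the same limits.

Finally, Theorem \ref{main} concerns arbitrary bounded time intervals as $\vep\to0$. It does
not assert that $T^\vep=\infty$ almost surely for a fixed $\vep>0$, and it says nothing about
blow-up from data outside $\mathcal A$.

\end{document}
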